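\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}
\calclayout

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
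\numberwithin{equation}{section}

\begin{document}

\title[Canonical rings of non-K\"ahler manifolds]{Finite generation of canonical rings for non-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The canonical ring of a compact K\"ahler manifold is finitely generated, and the moduli part of its canonical bundle formula is b-nef. Both statements fail for general compact complex manifolds. We prove them in every dimension for manifolds which carry a bounded sequence of Hermitian metrics with torsion tending to zero. This class contains all submanifolds of iterated principal torus bundles over K\"ahler manifolds. We also prove them for pluriclosed manifolds in relative dimension at most~$3$, so that every compact pluriclosed manifold of dimension at most~$5$ has finitely generated canonical ring. For this we show that, in any relative dimension, the twisted cohomology of a family with pluriclosed total space is a polarized variation of Hodge structure. Without a metric hypothesis, every section ring of a projective manifold is a canonical ring up to a Veronese subring, already in relative dimension~$2$.
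\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the canonical ring
\[
R(X)=\bigoplus_{m\ge 0}\mathrm{H}^0(X,mK_X)
\]
of a compact complex manifold $X$ which is not assumed to be K\"ahler, and with the canonical bundle formula, through which this ring is usually computed. Our point of departure is the following theorem.

\begin{theorem}[{\cite{BCHM}, \cite{FM}, \cite{Fujino}}]
\label{thm-kahler}
The canonical ring of a compact K\"ahler manifold is finitely generated.
\end{theorem}

In its proof one replaces $K_X$ by a $\QQ$-divisor $K_Y+\Delta+M$ on the base $Y$ of the Iitaka fibration, which is projective. The K\"ahler hypothesis serves to show, by Hodge theory, that the moduli part $M$ is b-nef, cf.~\cite{Kawamata}, \cite{Ambro}. Prokhorov and Shokurov~\cite{PS} conjectured that the moduli part of an lc-trivial fibration is even b-semi-ample. This has been proved for projective fibrations in~\cite{BFMT}, and for log smooth compact K\"ahler fibrations in~\cite{OpenAI}.

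Much less is known without a K\"ahler metric. In their study of pluricanonical representations, Loginov and Shramov~\cite{LS} proved the conjecture in relative dimension~$1$ for an arbitrary compact total space and a projective base. They also pointed out that a family of two-dimensional tori constructed by Atiyah~\cite{Atiyah} has negative moduli part. Moreover, Wilson~\cite{Wilson} found a compact complex fourfold whose canonical ring is not finitely generated, see also \cite[Example~6.4]{Fujino}. A variation on his construction shows that in relative dimension~$2$ canonical rings are essentially arbitrary.

\begin{proposition}
\label{prop-arbitrary}
Let $L$ be a line bundle on a projective manifold $Y$ of positive dimension. There is a compact complex manifold $X$ of dimension $\dim Y+2$ such that
\[
\bigoplus_{k\ge0}\mathrm{H}^0(X,2kK_X)\cong\bigoplus_{k\ge0}\mathrm{H}^0(Y,2kL).
\]
\end{proposition}

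So some hypothesis is unavoidable, and one is led to ask

\begin{question}
Which conditions on Hermitian metrics, weaker than the K\"ahler condition, force the moduli part to be b-nef and the canonical ring to be finitely generated?
\end{question}

We consider two such conditions. A Hermitian metric $\omega$ is \emph{pluriclosed} if $\partial\db\omega=0$, and a manifold is pluriclosed if it carries such a metric. For instance, all compact complex surfaces are pluriclosed. We call a compact complex manifold \emph{asymptotically K\"ahler} if it carries Hermitian metrics $\omega_0,\omega_1,\omega_2,\ldots$ with
\begin{equation}
\label{eq-AK}
\omega_j\le\omega_0\qquad\text{and}\qquad \sup|d\omega_j|_{\omega_j}\longrightarrow 0 .
\end{equation}
The metrics $\omega_j$ may collapse, and their curvature is not restricted. Besides K\"ahler manifolds, this class contains Vaisman manifolds, Calabi--Eckmann manifolds, complex parallelizable nilmanifolds, and all their submanifolds, see Example~\ref{exam-AK}. Our main result is

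\begin{theorem}
\label{main-theorem}
Let $X$ be a compact complex manifold. Suppose that one of the following holds:
\begin{enumerate}
\item $X$ is asymptotically K\"ahler;
\item $X$ is pluriclosed and $\kappa(X)\ge\dim X-3$;
\item $X$ is pluriclosed and a very general fiber of its Iitaka fibration is in Fujiki's class~$\mathcal C$.
\end{enumerate}
Then the ring $R(X)$ is finitely generated.
\end{theorem}

\begin{corollary}
\label{cor-five}
The canonical ring of a compact pluriclosed manifold of dimension at most~$5$ is finitely generated.
\end{corollary}

Theorem~\ref{main-theorem} comes from a canonical bundle formula. Let us call a fibration $\sigma\colon X\to Y$ from a compact complex manifold to a projective manifold \emph{admissible} if either $X$ is asymptotically K\"ahler, or $X$ is pluriclosed and a very general fiber has dimension at most~$3$ or is in class~$\mathcal C$.

\begin{theorem}
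\label{thm-cbf}
Let $\sigma\colon X\to Y$ be an admissible fibration. Let $R$ be a $\QQ$-divisor on $X$ such that $K_X+R\sim_\QQ\sigma^*D$ for a $\QQ$-divisor $D$ on $Y$. Suppose that for a typical fiber $F$ the divisor $R|_F$ is effective and the pair $(F,R|_F)$ is klt. Write
\[
K_X+R\sim_\QQ\sigma^*(K_Y+\Delta+M),
\]
where $\Delta$ is the discriminant. Then the moduli part $M$ is b-nef.
\end{theorem}

The same method extends Viehweg's additivity theorem.

\begin{corollary}
\label{cor-viehweg}
Let $X$ be asymptotically K\"ahler, and let $f\colon X\to V$ be a fibration onto a projective manifold of general type with very general fiber $F$. Then $\kappa(X)=\kappa(F)+\dim V$.
\end{corollary}

For pluriclosed manifolds, the role of classical Hodge theory is played by the next theorem, which puts no restriction on the fibers.

\begin{theorem}
\label{thm-vhs}
Let $f\colon Z\to U$ be a proper holomorphic submersion, let $\omega$ be a pluriclosed metric on $Z$, and put $H=i(\partial\omega-\db\omega)$. Then the cohomology groups of the operator $d+H\wedge$ on the fibers of $f$ form a polarized complex variation of Hodge structure on $U$.
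\end{theorem}

The Hodge decomposition of the twisted cohomology of a single pluriclosed manifold is due to Cavalcanti~\cite{Cavalcanti}. Variations of twisted cohomology for generalized complex and generalized K\"ahler manifolds were studied by Baraglia~\cite{Baraglia}. The absence of pluriclosed metrics on twistor-type families of tori, such as Atiyah's, is discussed in~\cite{WYZ}.

\begin{remark}
We do not prove that the moduli part is b-semi-ample. Nor do we settle finite generation for all pluriclosed manifolds of dimension at least~$6$. The condition on the fibers is used only once, in the proof of Proposition~\ref{prop-pluriclosed}.
\end{remark}

\subsection*{Sketch of proof}
After a cyclic covering, the moduli part is represented by a summand of the Hodge bundle $f_*K_{Z/U}$ of a smooth family $f\colon Z\to U$. The main task is to show that this bundle has semi-positive curvature. In the K\"ahler case one represents the derivative of a holomorphic volume form by a primitive form.

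For an arbitrary Hermitian metric $\omega$ we choose a representative which minimizes a certain energy. Its failure to be primitive is bounded by $\sup|d\omega|^2$ times this energy. The energy is linear in $\omega$, so it remains bounded along a sequence~\eqref{eq-AK}. This settles the asymptotically K\"ahler case (Proposition~\ref{prop-AK}); no information on the small eigenvalues of the collapsing metrics is needed.

In the pluriclosed case, the Hodge bundle lies in the extreme piece of the variation given by Theorem~\ref{thm-vhs}. We show that it is cut out there by a flat subbundle. Over a quasi-projective base, Deligne's semisimplicity theorem then gives semi-positivity (Proposition~\ref{prop-pluriclosed}).

In Proposition~\ref{prop-nef} we extend the resulting metric over the degenerate fibers by estimating periods. Finally, following Fujino and Mori, we identify a Veronese subring of $R(X)$ with one of the log canonical ring of a projective klt pair, and apply~\cite{BCHM}.

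\section{Preliminaries}

\subsection{Complex manifolds}
We use the terminology of~\cite{Ueno}. A \emph{fibration} is a proper surjective holomorphic map with connected fibers. A \emph{typical} point is a point outside a proper analytic subset, and a \emph{very general} point is one outside a countable union of such subsets. We freely use equivariant resolution of singularities~\cite{BM}, Hironaka's flattening theorem~\cite{Hironaka}, and its consequence that every modification of a compact complex variety is dominated by a projective one. Manifolds in class~$\mathcal C$, that is, manifolds bimeromorphic to compact K\"ahler manifolds, satisfy the $\partial\db$-lemma~\cite{DGMS}.

A meromorphic $m$-canonical form $s=g\,(dz_1\wedge\ldots\wedge dz_N)^{\otimes m}$ defines a measure
\[
|s|^{2/m}=|g|^{2/m}\prod_k i\,dz_k\wedge d\bar z_k .
\]
On a modification we always pull $s$ back as a differential form. The relation $K_X+R\sim_\QQ\sigma^*D$ means that there is such an $s$ with $\frac1m\dv(s)=\sigma^*D-R$.

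\subsection{Hermitian metrics}
We identify a metric with its form $\omega=i\sum e_k\wedge\bar e_k$, where $e_k$ is a unitary coframe. On a manifold of dimension $n$ we put $dV=\omega^n/n!$, and we write $\varepsilon_k=i^{k^2}$. Multiplication by $\omega$ is a pointwise isometry from $(n-1,0)$-forms onto $(n,1)$-forms, and
\begin{equation}
\label{eq-norm}
\varepsilon_{n-1}\,\gamma\wedge\bar\gamma\wedge\omega=|\gamma|^2dV
\end{equation}
for $\gamma$ of type $(n-1,0)$. For $\eta$ of type $(n-1,1)$, the Lefschetz decomposition and the pointwise Hodge--Riemann relations give
\begin{equation}
\label{eq-HR}
\varepsilon_n\,\eta\wedge\bar\eta=\left(|\omega\wedge\eta|^2-|\eta|^2\right)dV .
\end{equation}

\subsection{Hodge bundles}
\label{subsec-hodge}
Semi-positivity of Hermitian bundles is understood in the sense of Griffiths. We will check it by the following standard criterion.

\begin{lemma}
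\label{lem-curvature}
Consider a flat bundle with connection $\nabla$ and a flat Hermitian form $Q$, and a holomorphic subbundle $\cE$ on which $Q$ is positive definite. Suppose that for every embedded disc with coordinate $t$, and every holomorphic section $u$ of $\cE$ over it such that $u'=\nabla_{\partial/\partial t}u(0)$ is $Q$-orthogonal to the fiber of $\cE$ at $0$, one has $Q(u',u')\le0$. Then $\cE$ is semi-positive.
\end{lemma}

\begin{proof}
The Chern connection of $\cE$ is the $Q$-orthogonal projection of $\nabla$. Every vector at $0$ extends to a holomorphic section $u$ whose Chern derivative vanishes at $0$. For such a section, the curvature evaluated on $u(0)$ equals $-\partial_t\partial_{\bar t}Q(u,u)=-Q(u',u')$.
\end{proof}

Let $f\colon Z\to U$ be a proper holomorphic submersion of relative dimension $n$, possibly with disconnected fibers $Z_y$. If $h^0(Z_y,K_{Z_y})$ is constant, then $\cK=f_*K_{Z/U}$ is a vector bundle compatible with base change. We call it the \emph{Hodge bundle} of $f$. It is a holomorphic subbundle of the flat bundle with fibers $\mathrm{H}^n(Z_y,\CC)$, and we give it the metric induced by $Q(a,b)=\varepsilon_n\int_{Z_y}a\wedge\bar b$.

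\subsection{Variations of Hodge structure}
A \emph{polarized complex variation of Hodge structure} is a flat bundle $\cH$ with a flat Hermitian form $S$ and a smooth $S$-orthogonal decomposition $\cH=\bigoplus_{q\ge0}\cH^q$ such that $(-1)^qS$ is positive definite on $\cH^q$, the subbundles $\cH^{\le q}$ are holomorphic, and $\nabla_v\cH^{\le q}\subset\cH^{\le q+1}$ for all vector fields $v$. By Lemma~\ref{lem-curvature}, the bundle $\cH^0$ is semi-positive.

\begin{lemma}
\label{lem-deligne}
Let $\cH$ be such a variation on a smooth quasi-projective variety, and let $\cW\subset\cH$ be a flat subbundle. Then $\cH^0\cap\cW$ is a holomorphic subbundle, and it is semi-positive for the metric $S$.
\end{lemma}

\begin{proof}
By \cite[Proposition~1.13]{Deligne} there is an isomorphism of variations $\cH\cong\bigoplus\cS_k\otimes V_k$, where $\cS_k$ are polarized variations with pairwise non-isomorphic irreducible monodromy, and $V_k$ are graded vector spaces. Shift the gradings so that the first non-zero piece of $\cS_k$ is $\cS_k^0$. Then $\cH^0=\bigoplus\cS_k^0\otimes V_k^0$. By Schur's lemma the summands $\cS_k\otimes V_k$ are $S$-orthogonal, and on each of them $S$ is the product of the polarization of $\cS_k$ and a Hermitian form on $V_k$, which must be positive on $V_k^0$. Also, $\cW=\bigoplus\cS_k\otimes W_k$ for some subspaces $W_k\subset V_k$. Hence
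\[
\cH^0\cap\cW=\bigoplus\cS_k^0\otimes(V_k^0\cap W_k)
\]
is an orthogonal sum of copies of the semi-positive bundles $\cS_k^0$.
\end{proof}

\section{Preparations}

We first check that our two classes of manifolds are stable under the constructions to be used later.

\begin{lemma}
\label{lem-stable}
Let $\pi\colon Z\to X$ be a holomorphic map of compact complex manifolds.
\begin{enumerate}
\item If $\pi$ is projective (for instance, an embedding) and $X$ is pluriclosed or asymptotically K\"ahler, then so is $Z$.
\item If $\pi$ is a holomorphic principal bundle whose group is a compact complex torus, and $X$ is asymptotically K\"ahler, then so is $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A relatively ample line bundle has a metric whose curvature $\Theta$ is positive on $\ker d\pi$ at every point; to get it, glue Fubini--Study weights by a partition of unity on $X$. For a metric $\omega$ on $X$, the form $\frac12\pi^*\omega+\epsilon\Theta$ is positive for small $\epsilon\in(0,1)$, by compactness. Put $\omega'=\pi^*\omega+\epsilon\Theta$. This metric is pluriclosed if $\omega$ is. Since $\omega'\ge\frac12\pi^*\omega$ and $d\omega'=\pi^*d\omega$, we have $\sup|d\omega'|_{\omega'}\le 2^{3/2}\sup|d\omega|_\omega$. Applied to a sequence~\eqref{eq-AK}, this gives a sequence of the same kind on $Z$.

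(2) Choose a principal connection $(\theta_1,\ldots,\theta_r)$ of type $(1,0)$. The forms $d\theta_k$ are pulled back from $X$. Put $\omega_j'=\pi^*\omega_j+\epsilon_j\sum i\,\theta_k\wedge\bar\theta_k$. Then $|\theta_k|=\epsilon_j^{-1/2}$, so
\[
|d\omega_j'|_{\omega_j'}\le|d\omega_j|_{\omega_j}+2\epsilon_j^{1/2}\sum_k|d\theta_k|_{\omega_j}.
\]
It suffices to let $\epsilon_j$ tend to zero fast enough.
\end{proof}

\begin{example}
\label{exam-AK}
By Lemma~\ref{lem-stable}, every submanifold of an iterated principal torus bundle over a compact K\"ahler manifold is asymptotically K\"ahler. This covers Calabi--Eckmann manifolds and complex parallelizable nilmanifolds. A suitably normalized Vaisman metric with Lee form $\theta$ equals $\omega_b+\theta\wedge J\theta$, where $d\theta=0$ and $\omega_b=\pm dJ\theta$ is semi-positive. The metrics $\omega_b+\frac1j\theta\wedge J\theta$ show that compact Vaisman manifolds are asymptotically K\"ahler as well.
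\end{example}

Next, we need a bound for periods in a degeneration which may be non-K\"ahler. Let $\DD$ be the unit disc with coordinate $t$.

\begin{lemma}
\label{lem-periods}
Let $g\colon Z\to\DD$ be a proper holomorphic map from a manifold of dimension $n+1$ which is a submersion over $\DD\setminus\{0\}$. Let $\Omega$ be a holomorphic $(n+1)$-form on $Z\setminus Z_0$, and put $u_t=(\Omega/dt)|_{Z_t}$. Let $c\in\QQ$, and suppose that $|t|^{-2c'}|\Omega|^2$ is integrable near $Z_0$ for all $c'<c$. Then the monodromy on $\mathrm{H}^n(Z_t,\CC)$ is quasi-unipotent, and for some $N$ the coordinates of $[u_t]$ in a flat frame are $O\big(|t|^{c-1}\left|\log|t|\right|^N\big)$ in every sector.
\end{lemma}

\begin{proof}
We use the following result of \cite[\S2]{Steenbrink}. If $Z_0$ has simple normal crossing support, then $R^ng_*\Omega^\bullet_{Z/\DD}(\log Z_0)$ is a vector bundle on which the Gauss--Manin connection has a logarithmic pole, and the eigenvalues of the residue lie in $\QQ\cap[0,1)$. This rests on a local computation along $Z_0$ and requires no K\"ahler metric. In particular, the monodromy is quasi-unipotent, and the flat coordinates of any holomorphic section of this bundle grow at most like a power of $\left|\log|t|\right|$.

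Make a base change $t=\tau^k$ with $kc$ an integer, and resolve so that the central fiber has simple normal crossing support. Put $\Omega'=\tau^{-kc}\Omega$. Since $|\tau|^{\epsilon}|\Omega'|^2$ is integrable for all $\epsilon>0$, the form $\Omega'$ has at most logarithmic poles. Therefore $\Omega'/(d\tau/\tau)=k\,t^{1-c}u_t$ defines a holomorphic section of the above bundle for the new family.
\end{proof}

\section{Metrics with small torsion}

In this section, we prove semi-positivity of Hodge bundles in the asymptotically K\"ahler case. The idea of correcting the lift of a relative volume form comes from Berndtsson's treatment of the K\"ahler case \cite[\S4]{Berndtsson}.

\begin{proposition}
\label{prop-AK}
Let $f\colon Z\to U$ be a proper holomorphic submersion with constant $h^0(Z_y,K_{Z_y})$. Suppose that $Z$ carries Hermitian metrics satisfying~\eqref{eq-AK}. Then the Hodge bundle $\cK$ is semi-positive.
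\end{proposition}

\begin{proof}
Condition~\eqref{eq-AK} passes to submanifolds, so we may assume that $U=\DD$. We may also assume that the relative dimension $n$ is positive. Put $F=Z_0$. Let $u$ and $u'$ be as in Lemma~\ref{lem-curvature}. We have to show that $Q(u',u')\le0$.

By a \emph{lift} of $u$ we mean a smooth $(n,0)$-form $\hat u$ on $Z$ which restricts to $u(t)$ on every fiber. Since $dt\wedge\hat u$ is holomorphic, we can write
\[
\partial\hat u=dt\wedge\nu,\qquad \db\hat u=dt\wedge\eta .
\]
The restrictions of $\nu$ and $\eta$ to $F$ are well defined, have types $(n,0)$ and $(n-1,1)$, and their sum represents $u'$. Adding to $\hat u$ a form $dt\wedge\gamma$, where $\gamma$ has type $(n-1,0)$, changes them by $-\partial\gamma$ and $-\db\gamma$. By assumption $\int_F\nu\wedge\bar v=0$ for all $v\in\mathrm{H}^0(F,K_F)$, so $\nu|_F$ is $\partial$-exact by Serre duality. Hence there is a lift $\hat u_*$ with $\nu|_F=0$. We fix it; it does not depend on any metric.

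Now let $\omega\le\omega_0$ be a metric on $Z$. For a lift $\hat u$, write
\[
\omega\wedge\hat u=dt\wedge\alpha,\qquad
\db\omega\wedge\hat u=dt\wedge\beta,\qquad
\varepsilon_n\,\hat u\wedge\overline{\hat u}\wedge\omega=i\,dt\wedge d\bar t\wedge\mu,
\]
and define the energy $e(\hat u,\omega)=\int_F\mu$. It is linear and monotone in $\omega$. Applying $\db$ to the first equation gives
\begin{equation}
\label{eq-primitive}
\omega\wedge\eta=-\beta-\db\alpha\qquad\text{on }F.
\end{equation}

At a point of $F$, choose a unitary coframe $e_0=\lambda\,dt,e_1,\ldots,e_n$ of $Z$, where $\lambda>0$. Write $\hat u=a\,e_1\wedge\ldots\wedge e_n+dt\wedge\gamma'$, where $\gamma'$ involves only $e_1,\ldots,e_n$. Then $\alpha|_F=\omega\wedge\gamma'$. By~\eqref{eq-norm}, applied on $Z$, we obtain
\begin{equation}
\label{eq-energy}
\mu|_F=\lambda^2|\hat u|^2\,dV_F=\left(\lambda^2|u(0)|^2+\big|\alpha|_F\big|^2\right)dV_F .
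\end{equation}
Moreover, $\big|\beta|_F\big|\le\lambda|dt\wedge\beta|\le C\lambda\,|d\omega|\,|\hat u|$, where $C$ depends only on $n$. Thus the $L^2$-norm on $F$ satisfies
\begin{equation}
\label{eq-beta}
\|\beta\|^2\le C^2\sup|d\omega|^2_\omega\cdot e(\hat u,\omega).
\end{equation}

Let $\alpha_*$ be the $(n,1)$-form on $F$ attached to $\hat u_*$. By Hodge theory for $\db$ on the compact Hermitian manifold $F$, there is an orthogonal decomposition into smooth forms
\[
\alpha_*=\db w-\omega\wedge\gamma,
\]
where $\gamma$ has type $(n-1,0)$ and $\omega\wedge\gamma$ is orthogonal to all $\db$-exact forms. By~\eqref{eq-norm}, the last condition says that $\int_F\gamma\wedge\overline{\db v}=0$ for all smooth $(n,0)$-forms $v$. By Stokes' formula, this means that $\partial\gamma=0$.

Extend $\gamma$ to $Z$ and take the lift $\hat u=\hat u_*+dt\wedge\gamma$. It still has $\nu|_F=0$, so $u'=[\eta]$. It has $\alpha|_F=\db w$, so $\omega\wedge\eta=-\beta$ on $F$ by~\eqref{eq-primitive}. Finally, $\|\alpha\|\le\|\alpha_*\|$, so that \eqref{eq-energy} gives
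\[
e(\hat u,\omega)\le e(\hat u_*,\omega)\le e(\hat u_*,\omega_0).
\]
Combining this with \eqref{eq-HR} and \eqref{eq-beta}, we get
\[
Q(u',u')\le\|\omega\wedge\eta\|^2\le C^2\sup|d\omega|_\omega^2\cdot e(\hat u_*,\omega_0).
\]
Neither $Q(u',u')$ nor $e(\hat u_*,\omega_0)$ depends on $\omega$. It remains to take $\omega=\omega_j$ and let $j\to\infty$.
\end{proof}

\section{Pluriclosed metrics}

In this section, we prove Theorem~\ref{thm-vhs} and apply it to Hodge bundles. If $\omega$ is pluriclosed, then $H=i(\partial\omega-\db\omega)$ is a real closed form, so $d_H=d+H\wedge$ is a real operator with square zero. Since $i\,d\omega+H=2i\,\partial\omega$, we have
\begin{equation}
\label{eq-conjugate}
d_H(e^{i\omega}\wedge\phi)=e^{i\omega}\wedge(d\phi+2i\,\partial\omega\wedge\phi).
\end{equation}

Let $(F,\omega)$ be a compact pluriclosed manifold of dimension $n$. Denote by $A$ the space of all smooth complex forms on $F$, and by $A^{\bullet,\le q}$ the subspace of forms of antiholomorphic degree at most $q$. Let $a\mapsto a^{T}$ be the anti-automorphism of $A$ which is multiplication by $(-1)^{k(k-1)/2}$ in degree $k$. Define a Hermitian form
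\[
S(a,b)=i^n\int_Fa^T\wedge\bar b .
\]
It coincides with $Q$ on $n$-forms. It is invariant under multiplication of both arguments by $e^B$ for a real $2$-form $B$, because $(e^B)^T=e^{-B}$. Stokes' formula and the equality $H^T=-H$ give
\begin{equation}
\label{eq-skew}
S(d_Ha,b)=-S(a,d_Hb).
\end{equation}
Hence $S$ descends to the twisted cohomology $\ker d_H/\operatorname{im}d_H$.

The next statement is due to Cavalcanti~\cite{Cavalcanti}. We give a short proof, since we need its precise form.

\begin{proposition}
\label{prop-cavalcanti}
There is a pointwise defined $S$-orthogonal decomposition $A=\bigoplus_{q=0}^nA_q$ such that
\[
\bigoplus_{j\le q}A_j=e^{i\omega}\wedge A^{\bullet,\le q}
\]
and $(-1)^qS$ is positive definite on $A_q$. The Laplacian of $d_H$ for the inner product $\bigoplus(-1)^qS|_{A_q}$ preserves every $A_q$. Every $d_H$-closed form in $A_0$ is harmonic.
\end{proposition}

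\begin{proof}
Take a unitary coframe at a point, and put $\kappa_k=i\,e_k\wedge\bar e_k$. The products $a_1\wedge\ldots\wedge a_n$ with
\[
a_k\in\{e^{i\kappa_k},\ e_k,\ e^{-i\kappa_k},\ \bar e_k\}
\]
form a basis of the exterior algebra. Let $A_q$ be spanned by the products having exactly $q$ factors of the last two kinds. Multiplication by $e^{-i\kappa_k}$ turns the four possible factors into $1$, $e_k$, $1-2i\kappa_k$, $\bar e_k$. This proves the formula for $\bigoplus_{j\le q}A_j$. Also, $\overline{A_q}=A_{n-q}$. These two properties show that $A_q$ does not depend on the coframe.

For $n=1$, the four basis elements are orthogonal for the integrand of $S$, and their squares are $2\omega$, $\omega$, $-2\omega$, $-\omega$. For arbitrary $n$, the integrand is the product of these one-dimensional pairings. This gives the orthogonality and the signs.

By~\eqref{eq-conjugate}, the operator $d_H$ maps $A_q$ into $\bigoplus_{j\le q+1}A_j$. As it is real, it also maps $A_q$ into $\bigoplus_{j\ge q-1}A_j$. So $d_H=\delta_-+\delta_0+\delta_+$, where the summands change $q$ by $-1$, $0$, $1$. From $d_H^2=0$ we get $\delta_\pm^2=0$. By~\eqref{eq-skew}, the adjoint of $d_H$ is $d_H^*=\delta_--\delta_0+\delta_+$. Therefore
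\[
d_Hd_H^*+d_H^*d_H=2(\delta_+\delta_-+\delta_-\delta_+-\delta_0^2),
\]
which preserves $A_q$. A closed form in $A_0$ is killed by each of $\delta_-,\delta_0,\delta_+$, hence by $d_H^*$.
\end{proof}

The Laplacian is elliptic, because $d_H$ has the same symbol as $d$. So the twisted cohomology is the $S$-orthogonal sum of the spaces $\cH^q$ of harmonic forms in $A_q$. The harmonic projection preserves each $A_q$. Thus a closed form in $e^{i\omega}\wedge A^{\bullet,\le q}$ has its class in $\cH^{\le q}$.

\begin{proof}[Proof of Theorem~\ref{thm-vhs}]
Over a ball in $U$, choose a smooth trivialization of $f$ with fiber $F$. Then $H=H_0+dB$, where $H_0$ is pulled back from $F$ and $B$ is a real $2$-form. Multiplication by $e^B$ intertwines $d_H$ with $d_{H_0}$, and so identifies the twisted cohomology of all fibers over the ball. This defines a flat connection $\nabla$ which preserves $S$.

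Let $\hat a$ be a form on $Z$ whose restrictions to the fibers are $d_H$-closed. Then, for a tangent vector $v$ at $y\in U$ and any lift $\hat v$ of $v$ along $Z_y$,
\begin{equation}
\label{eq-GM}
\nabla_v[\hat a]=\big[(\iota_{\hat v}d_H\hat a)|_{Z_y}\big].
\end{equation}
Indeed, $d_H\hat a$ restricts to zero on the fibers, so the right hand side is independent of the lift and is compatible with multiplication by $e^B$. Thus we may assume that $H=H_0$ and that $\hat v$ is the product lift. In this case $\iota_{\hat v}d_H\hat a=\mathcal L_{\hat v}\hat a-d_H\iota_{\hat v}\hat a$, which proves~\eqref{eq-GM}. In particular, $\nabla$ does not depend on the choices, and we obtain a flat bundle $\cH$ on $U$.

The Laplacians of the fibers depend smoothly on $y$ and have kernels of constant dimension. So the spaces $\cH^q$ form smooth subbundles, and every smooth section of $\cH^{\le q}$ is represented by a form $\hat a=e^{i\omega}\wedge\hat\phi$, where $\hat\phi$ has antiholomorphic degree at most $q$ on $Z$. By~\eqref{eq-conjugate}, we have $d_H\hat a=e^{i\omega}\wedge\chi$, where $\chi$ has antiholomorphic degree at most $q+1$ and restricts to zero on the fibers. Hence
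\[
\nabla_v[\hat a]=\big[(e^{i\omega}\wedge\iota_{\hat v}\chi)|_{Z_y}\big]\in\cH^{\le q+1}.
\]
If $v$ has type $(0,1)$, we can take $\hat v$ of type $(0,1)$, and then this class lies in $\cH^{\le q}$. So $\cH^{\le q}$ is holomorphic and satisfies the transversality condition.
\end{proof}

\begin{proposition}
\label{prop-pluriclosed}
Let $f\colon Z\to U$ be a proper holomorphic submersion of relative dimension $n$ with constant $h^0(Z_y,K_{Z_y})$. Suppose that $Z$ is pluriclosed and $U$ is a smooth quasi-projective variety. Suppose also that $n\le3$, or that some fiber satisfies the $\partial\db$-lemma. Then the Hodge bundle $\cK$ is semi-positive.
\end{proposition}

\begin{proof}
Let $\cW\subset\cH$ consist of the classes represented by forms with components only in degrees $n,n+2,n+4,\ldots$ This condition is preserved by the operators $e^B$, so $\cW$ is a flat subbundle. A holomorphic $n$-form $u$ on a fiber is $d_H$-closed and equals $e^{i\omega}\wedge u$. This gives an isometric embedding $\cK\subset\cH^0\cap\cW$. It is holomorphic by~\eqref{eq-GM}, applied to $\hat a=e^{i\omega}\wedge\hat u$, where $\hat u$ is an $(n,0)$-form lifting a holomorphic section of $\cK$. By Lemma~\ref{lem-deligne}, it is enough to show that $\cK=\cH^0\cap\cW$. Both sides have constant rank, so we may check this on one fiber $F$.

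Let $\psi=e^{i\omega}\wedge\sum_p\phi_p$ be a non-zero closed form on $F$, where $\phi_p$ has type $(p,0)$. Suppose that $\psi=a+d_Hb$, where $a$ has components only in degrees $n,n+2,\ldots$ The part of $\psi$ whose parity differs from that of $n$ is exact and lies in $A_0$. It is therefore harmonic, and so it vanishes. Let $p$ be minimal with $\phi_p\ne0$, and suppose that $p<n$. Then $p\le n-2$, and $\phi_p$ is the component of $\psi$ of lowest degree.

If $n\le3$, then $p\le1$. Comparing the components of degree $p$, we get $\phi_0=0$ if $p=0$, and $\phi_1=db_0$ for a function $b_0$ if $p=1$. In the second case $b_0$ is holomorphic, so $\phi_1=0$. This is a contradiction.

Now let $F$ satisfy the $\partial\db$-lemma. Then the closed form $\partial\omega$ is exact, so $H=dB$ on $F$. We get $e^B\psi=e^Ba+d(e^Bb)$, whence $\phi_p$ is exact. Being of type $(p,0)$, it vanishes by the $\partial\db$-lemma, which is again a contradiction.

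Thus $p=n$, and $\psi=\phi_n$ is a holomorphic $n$-form.
\end{proof}

\section{Canonical bundle formula}

Let $\sigma\colon X\to Y$ be a fibration from a compact complex manifold to a projective manifold of dimension $d$, and let $s$ be a non-zero meromorphic $m$-canonical form on $X$. Given local coordinates $t_1,\ldots,t_d$ on $Y$, we divide $s$ by $(dt_1\wedge\ldots\wedge dt_d)^{\otimes m}$ and obtain a meromorphic $m$-canonical form $s_y$ on a typical fiber $X_y$. The function
\[
I(y)=\int_{X_y}|s_y|^{2/m}
\]
is the density of the measure $\sigma_*|s|^{2/m}$ in these coordinates.

\begin{assumptions}
\label{assumptions}
The fibration $\sigma$ is admissible. For very general $y$, a meromorphic function $g$ on $X_y$ satisfies $\int_{X_y}|g|^2|s_y|^{2/m}<\infty$ if and only if it is constant.
\end{assumptions}

\begin{lemma}
\label{lem-cover}
Under Assumptions~\ref{assumptions}, there are a compact, possibly disconnected, manifold $Z$ with a holomorphic map $f\colon Z\to Y$, a meromorphic form $\Omega$ of top degree on $Z$, and a dense Zariski open subset $U\subset Y$ with the following properties. Over $U$ the map $f$ is a submersion and $\Omega$ is holomorphic. The form $u=\Omega/(dt_1\wedge\ldots\wedge dt_d)$ satisfies $Q(u,u)=mI$. The function $-\log I$ is smooth and plurisubharmonic on $U$.
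\end{lemma}

\begin{proof}
We use the usual cyclic covering, cf.~\cite{FM}. Take the closure of the set of $m$-th roots of $s$ in $\PP(\oo_X\oplus K_X)$, and let $Z$ be its projective $\mu_m$-equivariant resolution. The tautological form $\Omega$ satisfies $\Omega^{\otimes m}=s$, whence $Q(u,u)=mI$. Since $I$ is finite at a very general point, no pole of $\Omega$ dominates $Y$. Choose $U$ so that over it $f$ is a submersion, $h^0(Z_y,K_{Z_y})$ is constant, $\Omega$ is holomorphic, and $u$ is a nowhere vanishing section of $\cK$.

The map $Z\to X$ is projective and generically finite. By Lemma~\ref{lem-stable}, the manifold $Z$ is asymptotically K\"ahler or pluriclosed together with $X$. A very general fiber of $f$ is in class~$\mathcal C$ if that of $\sigma$ is. So $\cK$ is semi-positive by Proposition~\ref{prop-AK} or Proposition~\ref{prop-pluriclosed}.

The eigenbundles of $\mu_m$ are orthogonal holomorphic direct summands of $\cK$, so they are semi-positive too. A holomorphic form of top degree on $Z_y$ with the same character as $u$ equals $gu$, where $g$ is meromorphic on $X_y$ and $\int|g|^2|s_y|^{2/m}<\infty$. So $u$ generates its eigenbundle, and $-\log Q(u,u)$ is plurisubharmonic.
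\end{proof}

By a \emph{model} we mean a projective manifold $Y'$ with a birational morphism to $Y$. We keep the notation $I$ for the density of the same measure in local coordinates on $Y'$. Let $P\subset Y'$ be a prime divisor. Choose a smooth modification $X'$ of $X$ with a holomorphic map $\sigma'\colon X'\to Y'$, such that the union of the supports of $\dv(s)$ and $\sigma'^*P$ has simple normal crossings. For a prime divisor $T\subset X'$ put
\[
e_T=\tfrac1m\ord_Ts,\qquad k_T=\ord_T\sigma'^*P,
\]
and define
\begin{equation}
\label{eq-threshold}
c_P=\min_{\sigma'(T)=P}\frac{e_T+1}{k_T}.
\end{equation}
Under Assumptions~\ref{assumptions} we have $e_T>-1$ whenever $T$ dominates $Y'$. Hence, if $t$ is a local equation of $P$, the function $|t|^{-2c}I$ is integrable near a typical point of $P$ exactly when $c<c_P$. In particular, $c_P$ does not depend on $X'$.

We call a model $Y'$, together with a simple normal crossing divisor $B$, \emph{good} if $Y'\setminus B$ maps isomorphically onto an open subset of $U$. Every model is dominated by a good one. On a good model $I$ is smooth and positive outside $B$, so $c_P=1$ for $P\not\subset B$. Thus on every model we can define $\QQ$-divisors
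\[
\Delta_{Y'}=\sum_P(1-c_P)P,\qquad M_{Y'}=-K_{Y'}-\Delta_{Y'},
\]
where the canonical divisors are chosen compatibly.

\begin{proposition}
\label{prop-nef}
Under Assumptions~\ref{assumptions}, let $(Y',B)$ be a good model. Then $M_{Y'}$ is nef, and $M_{Y''}=\pi^*M_{Y'}$ for every model $\pi\colon Y''\to Y'$.
\end{proposition}

\begin{proof}
Take a small polydisc in $Y'$ in which $B=\{t_1\cdots t_r=0\}$. Let $c_l$ be the number~\eqref{eq-threshold} for the component $\{t_l=0\}$. The functions
\[
\rho=-\log I+\sum_{l=1}^r(c_l-1)\log|t_l|^2
\]
are local weights of a metric on $M_{Y'}$ over $Y'\setminus B$. They are plurisubharmonic by Lemma~\ref{lem-cover}. We will bound them from both sides.

\emph{Upper bound.} Let $T$ attain the minimum in~\eqref{eq-threshold} for $P=\{t_1=0\}$. Near a typical point $x\in T$ there are coordinates $z_j$ on $X'$ in which $t_1=z_1^{k_T}$ and $t_j=z_j$ for $2\le j\le d$, and in which the density of $|s|^{2/m}$ is comparable to $|z_1|^{2e_T}$. Integrating only over the part of the fiber which lies in this chart, we get
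\[
I\ge C^{-1}|z_1|^{2(e_T+1-k_T)}=C^{-1}|t_1|^{2(c_1-1)}
\]
near $\sigma'(x)$. The points $\sigma'(x)$ cover a dense Zariski open subset of $P$. So $\rho$ is locally bounded from above outside an analytic subset of codimension at least~$2$. By the extension theorems for plurisubharmonic functions, it extends to a plurisubharmonic function on the polydisc.

\emph{Lower bound.} Modify $Z$ so that it maps to $Y'$, without changing it over $Y'\setminus B$. In a flat frame, the class $[u]$ is a multivalued holomorphic vector-valued function outside $B$. Consider small discs parallel to the $t_l$-axis near a typical point of $\{t_l=0\}$. By Fubini's theorem, on almost all of them $|t_l|^{-2c'}I$ is integrable for all $c'<c_l$. Lemma~\ref{lem-periods} applies to a resolution of the family over such a disc. So all the local monodromies are quasi-unipotent, and on these discs $t_l^{1-c_l}[u]$ grows at most like a power of $\left|\log|t_l|\right|$.

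Substitute $t_l=\tau_l^k$ for $l\le r$, with $k$ so divisible that all $kc_l$ are integers and the monodromies become unipotent. Let $N_l$ be their logarithms. Then
\[
w=\prod_l\tau_l^{k(1-c_l)}\exp\Big(-\sum_l\frac{\log\tau_l}{2\pi i}N_l\Big)[u]
\]
is single-valued and holomorphic outside the coordinate hyperplanes. In its Laurent expansion in $\tau_l$, the coefficients of the negative powers are holomorphic functions of the other variables which vanish on a set of positive measure. Hence they vanish identically, and $w$ is holomorphic on the whole polydisc. The form $Q$ is constant in the flat frame, so $mI=Q(u,u)\le C|[u]|^2$. After shrinking the polydisc, we obtain
\begin{equation}
\label{eq-loglog}
\rho\ge-N\sum_{l=1}^r\log\big|\log|t_l|\big|-C
\end{equation}
for some constants $N$ and $C$.

Thus $M_{Y'}$ has a metric with plurisubharmonic weights whose Lelong numbers all vanish. By \cite[Corollary~6.4]{Demailly}, it is nef.

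For the last assertion we may replace $Y''$ by a good model whose boundary $B''$ contains $\pi^{-1}(B)$ and the exceptional locus of $\pi$. Write $M_{Y''}-\pi^*M_{Y'}=\sum b_lB_l''$. Locally $\rho''-\rho\circ\pi$ differs from $\sum b_l\log|t''_l|^2$ by a pluriharmonic function. By~\eqref{eq-loglog}, both $\rho''$ and $\rho\circ\pi$ have zero Lelong numbers. So all $b_l$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cbf}]
Choose $s$ with $\frac1m\dv(s)=\sigma^*D-R$. On a typical fiber $F$, the measure $|s_y|^{2/m}$ is finite because $(F,R|_F)$ is klt. It dominates a smooth volume form because $R|_F$ is effective. A meromorphic function which is square integrable for a smooth volume form is holomorphic, hence constant. So Assumptions~\ref{assumptions} hold.

The log canonical threshold of $\sigma^*P$ with respect to $(X,R)$ over a typical point of $P$ equals $c_P-\ord_PD$. Hence the discriminant is $\Delta_Y+D$, and the moduli part is $M_Y$. The same holds on every model, so the theorem follows from Proposition~\ref{prop-nef}.
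\end{proof}

\section{Canonical rings}

In this section, we transfer pluricanonical forms to the base and prove the remaining results. The argument follows the pattern of~\cite{FM}. For Theorem~\ref{main-theorem}, the manifold $V$ below will be a point.

\begin{proposition}
\label{prop-descent}
Let $f\colon X_0\to V$ be a holomorphic map from a compact complex manifold onto a projective manifold. Let $A$ be a divisor on $V$ with $\kappa(X_0,K_{X_0}+f^*A)\ge0$. Suppose that $f$ factors through the Iitaka fibration of $K_{X_0}+f^*A$. Then there are a smooth projective model $Y$ of the base of this fibration, with a morphism $h\colon Y\to V$, and a $\QQ$-divisor $D$ on $Y$ such that the following holds.
\begin{enumerate}
\item For every divisor $N$ on $V$ and all sufficiently divisible $k$ there are isomorphisms
\[
\mathrm{H}^0\big(X_0,k(K_{X_0}+f^*N)\big)\cong\mathrm{H}^0\big(Y,k(D+h^*N)\big)
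\]
compatible with multiplication.
\item If the Iitaka fibration has an admissible holomorphic model, then $D=K_Y+\Delta+M$, where $\Delta$ is effective, $(Y,\Delta)$ is klt, and $M$ is nef.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma\colon X\to Y$ be a holomorphic model of the Iitaka fibration, where $X$ is a smooth modification of $X_0$ and $h$ is a morphism. In case~(2) we take it admissible, using Lemma~\ref{lem-stable}. A very general fiber has Kodaira dimension zero, by \cite[Theorem~5.10]{Ueno} applied to $K_X+\sigma^*h^*A$. Fix a non-zero section of $m(K_{X_0}+f^*A)$, and view it as a meromorphic $m$-canonical form $s$. The form $s_y$ is holomorphic for typical $y$.

If $|g|^2|s_y|^{2/m}$ is integrable on a very general fiber, then $g$ has poles only along $\dv(s_y)$. So $gs_y^k$ is holomorphic for large $k$, and $g$ is constant. Thus Assumptions~\ref{assumptions} hold in case~(2).

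By the flattening theorem, we may pass to higher models so that $\sigma$ factors through a modification of $X_0$, possibly singular, which is equidimensional over $Y$. Then every prime divisor of $X$ whose image in $Y$ has codimension at least~$2$ is exceptional over $X_0$. This remains true for all higher models of $X$ and $Y$. In case~(2) we may therefore assume that $(Y,B)$ is a good model, that no component of $\dv(s)$ maps onto a prime divisor of $Y$ outside $B$, and that the union of the supports of $\dv(s)$ and $\sigma^*B$ has simple normal crossings. (To arrange this, first resolve $\dv(s)$, then shrink $U$, and make all further modifications over the complement of $U$.)

In the notation of~\eqref{eq-threshold}, put
\[
d_P=\min_{\sigma(T)=P}\frac{e_T}{k_T},\qquad D=\sum_Pd_PP .
\]
Take a section of $km(K_{X_0}+f^*N)$. Its ratio to $s^k$ is constant on very general fibers, so the section equals $gs^k$ for a rational function $g$ on $Y$. Conversely, $gs^k$ is a holomorphic section if and only if
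\[
\ord_T\sigma^*g+km\,(e_T+\ord_T\sigma^*h^*N)\ge0
\]
for all prime divisors $T\subset X$. It suffices to check this for $T$ which are not exceptional over $X_0$, so we may ignore those whose image has codimension at least~$2$. If $T$ dominates $Y$, the inequality holds because $e_T\ge0$. For the divisors $T$ which map onto $P$, the inequalities together say that $\ord_Pg+km(d_P+\ord_Ph^*N)\ge0$. This proves~(1).

In case~(2), put $\Delta=\Delta_Y+D$ and $M=M_Y$. Then $D=K_Y+\Delta+M$, and $M$ is nef by Proposition~\ref{prop-nef}. The divisor $\Delta$ is supported on $B$, and its coefficients are $1-c_P+d_P$. They lie in $[0,1)$, because $d_P<c_P\le d_P+1$ by~\eqref{eq-threshold}. So $(Y,\Delta)$ is klt.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
It suffices to show that some Veronese subring $R(X)^{(k)}$ is finitely generated. Indeed, let $a\neq0$ be homogeneous. Multiplication by $a^{k-1}$ embeds the sum of the graded pieces of degree congruent to $\deg a$ modulo $k$ into $R(X)^{(k)}$ as an ideal. So $R(X)$ is then a finite $R(X)^{(k)}$-module. In particular, we may assume that $\kappa(X)>0$.

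By Lemma~\ref{lem-stable}, the Iitaka fibration of $X$ has an admissible holomorphic model. Apply Proposition~\ref{prop-descent} with $V$ a point. The divisor $D=K_Y+\Delta+M$ is big, since $\dim Y=\kappa(X)$. Write $D\sim_\QQ A_Y+G$, where $A_Y$ is ample and $G$ is effective. For small rational $\epsilon>0$, the pair $(Y,\Delta+\epsilon G)$ is klt, and $M+\epsilon A_Y$ is ample. Adding a general effective $\QQ$-divisor in the class of the latter, we obtain a klt pair $(Y,\Gamma)$ with
\[
K_Y+\Gamma\sim_\QQ(1+\epsilon)D .
\]
Its log canonical ring is finitely generated by \cite[Corollary~1.1.2]{BCHM}. Hence so is a Veronese subring of $R(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-five}]
If $\kappa(X)\ge2$, then Theorem~\ref{main-theorem}(2) applies. If $\kappa(X)=1$, then by Proposition~\ref{prop-descent}(1) a Veronese subring of $R(X)$ is the section ring of an ample divisor on a curve, which is finitely generated. The case $\kappa(X)\le0$ is clear.
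\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-viehweg}]
The inequality $\kappa(X)\le\kappa(F)+\dim V$ always holds \cite[\S6]{Ueno}, so we may assume that $\kappa(F)\ge0$. Choose $m$ such that the image of $F$ under $|mK_F|$ has dimension $\kappa(F)$. The sheaf $f_*\oo_X(mK_X)$ is coherent, hence algebraic. So for a sufficiently ample $A$, the map $f$ factors through the Iitaka fibration of $K_X+f^*A$, and the base $Y$ of the latter has dimension at least $\kappa(F)+\dim V$. Take $D=K_Y+\Delta+M$ as in Proposition~\ref{prop-descent}. Then $D+h^*A$ is big.

Let $A_Y$ be ample on $Y$. For rational $\epsilon>0$, we have $\Delta+M+\epsilon A_Y\sim_\QQ\Gamma_\epsilon$, where $(Y,\Gamma_\epsilon)$ is a klt pair and $K_Y+\Gamma_\epsilon$ is big on a general fiber of $h$. For such a pair $K_{Y/V}+\Gamma_\epsilon$ is pseudo-effective, see \cite{BP} and \cite{PT}. Letting $\epsilon\to0$, we see that $D-h^*K_V$ is pseudo-effective. Choose a rational $\delta>0$ such that $K_V-\delta A$ is big. Then
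\[
(1+\delta)D=(D-h^*K_V)+h^*(K_V-\delta A)+\delta(D+h^*A)
\]
is big. Hence $\kappa(X)=\dim Y\ge\kappa(F)+\dim V$.
\end{proof}

It remains to show that a metric hypothesis cannot be omitted.

\begin{proof}[Proof of Proposition~\ref{prop-arbitrary}]
Let $W\to\PP^1$ be Atiyah's family, see \cite[\S10]{Atiyah} or~\cite{LS}. It is the quotient of the total space of $\oo(1)^{\oplus2}$ by the lattice generated by four global sections. Its relative canonical bundle is the pull-back of $\oo(-2)$, and fiberwise translations act trivially on $\oo(-2)$. Translation by one half of the first generator is a free involution $\iota$ of $W$ over $\PP^1$.

Choose a very ample $A$ on $Y$ such that $N=L+2A-K_Y$ is very ample. Let $b\colon Y_1\to Y$ be the blow-up of the base locus of a general pencil in $|A|$, with exceptional divisor $G$; we put $G=0$ if $Y$ is a curve. The pencil defines a morphism $g\colon Y_1\to\PP^1$, and
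\[
g^*\oo(1)=b^*A-G,\qquad K_{Y_1}=b^*K_Y+G .
\]
Let $Y_2\to Y_1$ be the double cover branched along a smooth member of $|2b^*N|$. The product of the covering involution and $\iota$ acts freely on the manifold $Y_2\times_{\PP^1}W$. Let $X$ be the quotient, and let $\sigma\colon X\to Y_1$ be the induced fibration. The bundle $2K_{Y_2}$ is equivariantly isomorphic to the pull-back of $2K_{Y_1}+2b^*N$. Therefore
\[
2K_X=\sigma^*\big(2K_{Y_1}+2b^*N-4g^*\oo(1)\big)=\sigma^*(2b^*L+6G).
\]
Since $\sigma$ has connected fibers and $G$ is effective and $b$-exceptional, we get $\mathrm{H}^0(X,2kK_X)\cong\mathrm{H}^0(Y,2kL)$ for all $k\ge0$, compatibly with multiplication.
\end{proof}

\end{document}
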